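\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\sub}{\subseteq}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
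\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tW}{\widetilde{W}}
\DeclareMathOperator{\emb}{emb}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\Var}{Var}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\title{The critical window for the square of a Hamilton cycle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05C80; Secondary 05C45, 60F05}

\begin{document}

\begin{abstract}
We find the limiting probability that $G_{n,p}$ contains the square of a Hamilton cycle throughout the critical window, which is centred at $\sqrt{e/n}+c/n$, for an explicit $c=2.7265\ldots$, and has width of order $n^{-5/4}$. The corresponding hitting time is asymptotically normal.
\end{abstract}

\maketitle

\section{Introduction}

For a few properties of random graphs we know not just the threshold but the whole shape of the transition. Hamiltonicity is the classical example. P\'osa~\cite{Posa} found the threshold, Koml\'os and Szemer\'edi~\cite{KS} found the limiting probability in the critical window, and by~\cite{AKS,Bol} the random graph process typically becomes Hamiltonian at the moment its minimum degree reaches two. (See~\cite{JLR} for background.) This paper gives the limit law for the \emph{square} of a Hamilton cycle, in which vertices at distance one or two along the cycle are adjacent.

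The problem of locating the threshold for the square is due to K\"uhn and Osthus~\cite{KO}, who showed that it is $n^{-1/2+o(1)}$. (For higher powers the order of the threshold follows from work of Riordan~\cite{Rio}.) The error was made polylogarithmic in~\cite{NS,FSST}. Kahn, Narayanan and Park~\cite{KNP}, building on~\cite{FKNP}, then proved that the threshold has order $n^{-1/2}$, and conjectured that it is $(1+o(1))\sqrt{e/n}$. Their conjecture was proved by Zhukovskii~\cite{Zhu}, whose theorem is, to our knowledge, the best previous result; the analogue for $k$th powers with $k\ge4$ was obtained independently by Makai, Pasch, Petrova and Schiller~\cite{MPPS}. These results leave open how far the transition is from $\sqrt{e/n}$, how wide it is, and what happens inside it. We answer all three questions. Write $\Phi$ for the standard normal distribution function and set
\[
c=2+\frac{3}{2e}+\frac1{e^2}+\frac{1}{2e^2(e-1)}=2.7265\ldots.
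\]

\begin{theorem}\label{main}
For fixed $x\in\mathbb R$ and
\[
p=\sqrt{\frac en}+\frac cn+\frac{x\sqrt{c\sqrt e}}{n^{5/4}},
\]
we have
\[
\pr(G_{n,p}\text{ contains the square of a Hamilton cycle})\to\Phi(x)\quad\text{as }n\to\infty.
\]
\end{theorem}

In particular, the first moment does not locate the window. The expected number of copies passes $1$ at $p=\sqrt{e/n}+O(n^{-3/2}\log n)$, but it must grow to $\exp[(2c/\sqrt e+o(1))\sqrt n]$ before a copy is likely to exist. By contrast, Chin~\cite{Chin} showed that non-linear Hamilton cycles in random hypergraphs appear as soon as their expected number diverges.

Nor is the normal law just a reflection of the fluctuating number of edges in $G_{n,p}$. Add the edges of $K_n$ one at a time in random order, and let $\tau$ be the number present when the square of a Hamilton cycle first appears.

\begin{theorem}\label{hit}
As $n\to\infty$,
\[
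n^{-3/4}\Big(\tau-\frac{\sqrt e}{2}\,n^{3/2}-\frac c2\,n\Big)
\]
converges in distribution to a normal variable with mean $0$ and variance $(c-2)\sqrt e/4$.
\end{theorem}

The proof shows that existence is essentially decided by a single statistic $Y$, which measures the growth rate of the number of squared paths of logarithmic length. That small subgraphs govern the number of spanning structures is familiar from Robinson and Wormald~\cite{RW} and Janson~\cite{Jan}. Closest to our use of this idea is~\cite{Chin}, where the count is divided by $e^Y$ for a similar $Y$. There $Y$ has bounded variance, while ours has variance of order $\sqrt n$, and our corrected second moment gives only a probability like $\exp[-n^{0.01}]$.

We raise this to $1-o(1)$ in two stages. First, in the spirit of Frieze~\cite{Fri}, we combine it with concentration: once $Y$ is subtracted, the logarithm of a smoothed count fluctuates by much less than $n^{1/4}$. This yields many copies with a few edges missing. Second, we repair the missing edges, without using any further random edges. The repair draws on the passage to a spread subfamily in~\cite{ALWZ}, the exchange of vertices through their random neighbourhoods in~\cite{JKV}, and the minimal fragments of Park and Pham~\cite{PP}. The theorems of~\cite{KNP,Zhu} are not used.

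Section~\ref{s:pre} collects the counting estimates and inequalities we need, and Section~\ref{s:proof} contains the proofs of Theorems~\ref{main} and~\ref{hit}.

\section{Preliminaries}\label{s:pre}

Throughout, $n$ is large, ``whp'' means with probability $1-o(1)$, and
\[
p=\sqrt{e/n}+O(1/n),\qquad\text{so that}\qquad |\log(n!\,p^{2n})|=O(\sqrt n).
\]
We identify graphs with their edge sets, write $\M=E(K_n)$ and $m=|\M|$, and fix
\[
\eps=10^{-3},\qquad y_0=\sqrt{n/e},\qquad K=\lceil\log n\rceil,\qquad M=n^{1/2+\eps}.
\]

Let $\sH$ be the square of the cycle on $\ZZ_n$, whose vertices we call \emph{positions}. An \emph{ordering} is a bijection $\pi:\ZZ_n\to[n]$. We put $H_\pi=\pi(\sH)$ and $\ov(\pi,\pi')=|H_\pi\cap H_{\pi'}|$, and call $\pi,\pi'$ \emph{close} if $\ov(\pi,\pi')>M$ and \emph{distant} otherwise. With $\ell_0=\lceil\log^2n\rceil$, the \emph{pins} are the edges $\{i\ell_0,i\ell_0+1\}$ of $\sH$, $0\le i<\lfloor n/\ell_0\rfloor$. Two orderings \emph{agree} on a set of pins if they agree at all positions in these pins.

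A \emph{square path} is a sequence of distinct vertices in which terms at most two apart are adjacent. The number of square paths in $\sH$ with $v$ vertices is $4n,6n,4n$ for $v=2,3,4$. For $5\le v\le n$ it is $2n$, and each such path runs through consecutive positions in order. (Only the edges $\{i,i+1\}$ of $\sH$ lie in two triangles.)

Write $\emb(J)$ for the number of embeddings of a graph $J$ in $\sH$ and, for connected $J$, let $\emb^*(J)=\emb(J)/n$ be their number up to rotation. A \emph{shape} is a connected subgraph $J$ of the square of the infinite path $\ZZ$, taken up to translation, with $2\le v(J)\le n$ vertices. Its \emph{deficit} is $j=2v(J)-3-|J|$. A connected subgraph of $\sH$ with at least two and fewer than $n/2$ vertices is a translate of a shape.

The next three statements are our counting estimates. The first two sharpen \cite[Propositions 2.1 and 2.2]{KNP}; for related bounds see~\cite{Zhu,MPPS}.

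\begin{proposition}\label{shapes}
Every shape $J$ has deficit $j\ge0$ and $\emb^*(J)\le24^{j+2}$. The shapes of deficit $0$ are the edge $\{0,2\}$ and those induced by intervals. For each $\theta>1$ there is a $C$ such that at most $\theta^vC^{j+1}$ shapes have $v$ vertices and deficit $j$.
\end{proposition}

Let $(\beta_2,\beta_3,\ldots)=(8,6,4,2,2,2,\ldots)$, so that $\beta_v$ is the sum of $\emb^*(J)$ over the $v$-vertex shapes of deficit $0$, and put
\[
\Sigma(y)=\sum_{v\ge2}\beta_v\,y^{2v-3}n^{2-v},\qquad \sigma^2=\Sigma(y_0)=4c\sqrt{n/e},\qquad \rho=y_0\Sigma'(y_0).
\]
Then, for $\lambda=o(1)$,
\begin{equation}\label{taylor}
\Sigma(y_0e^\lambda)=\sigma^2+\lambda\rho+O(\lambda^2\sqrt n),\qquad \rho=O(\sqrt n).
\end{equation}
Let $\Psi(y,z)=\sum_J\emb^*(J)y^{|J|}z^{v(J)-1}$, the sum being over shapes. Suppose $y\sim y_0$ and $z\le a/n$ with $a<e$ fixed. By Proposition~\ref{shapes}, the shapes of positive deficit contribute $O(1/n)$ to this sum, so
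\begin{equation}\label{psi}
\Psi(y,z)=O(n^{-1/2})\qquad\text{and}\qquad n\Psi(y,1/n)=\Sigma(y)+O(1).
\end{equation}

\begin{proposition}\label{overlap}
Fix an ordering $\pi$ and let $y\sim y_0$.

\textup{(a)} For any set $\cJ$ of pins, summing over the $\pi'$ that are distant from $\pi$ and agree with it on $\cJ$,
\[
\sum y^{\ov(\pi,\pi')}\le n!\,\exp\big[\Sigma(y)+O(n^{2\eps}+|\cJ|)\big]\,n^{-3|\cJ|/2}.
\]

\textup{(b)} Summing over the $\pi'$ close to $\pi$,
\[
\sum y^{\ov(\pi,\pi')}\le n!\,e^{-\Omega(M)}+n^5y^{2n}.
\]
\end{proposition}

For a graph $G$ on $[n]$ and vertices $u\neq v$, let $T_k(u,v)$ be the number of square paths $u,v,z_1,\ldots,z_k$ in $G\cup\{uv\}$.

\begin{proposition}\label{local}
If $G=H_\pi\cup G_{n,p}$, $r$ is a fixed positive integer and $k\le K$, then
\[
\E\, T_k(u,v)^r\le K^{O(1)}e^{kr}.
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{shapes}]
List the vertices from left to right, and call a vertex \emph{exceptional} if it has fewer than two earlier neighbours. The first has none and the second at most one. So $j\ge0$, there are at most $j+2$ exceptional vertices, and the case $j=0$ is as described. Since successive vertices differ by at most $2$, the shape is determined by the places of the exceptional vertices in the list and $O(1)$ choices for each. This leaves at most $\sum_{i\le j}\binom vi O(1)^{i+1}\le\theta^vC^{j+1}$ shapes.

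Cutting the list just before each exceptional vertex splits it into square paths. Embed these one at a time, each after the first being joined by an edge to an earlier one. Up to rotation, there are at most $4\cdot6$ choices for each path.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{overlap}]
We use the bound $(n-u)!/n!\le(e^{u/n}/n)^u$, valid for $0\le u\le n$.

(a) Let $I$ be the set of edges of $\sH$ that $\pi'$ maps into $H_\pi$. It contains $\cJ$ and covers $v\le2M$ positions. The number of $\pi'$ giving $I$ is at most $(n-v)!\prod\emb(J)$, over the components $J$ of $I$, and $\emb(J)$ can be replaced by $\emb^*(J)$ if $J$ contains a pin of $\cJ$. Also $(n-v)!\le n!\,n^{-v}e^{O(n^{2\eps})}$.

Give $J$ the weight $\emb(J)y^{|J|}n^{-v(J)}$ if it contains no pin of $\cJ$, and the weight $n^{3r/2}\emb^*(J)y^{|J|}n^{-v(J)}$ if it contains $r\ge1$ of them. The possible components of the first kind have total weight at most $n\Psi(y,1/n)$. For the second kind, $v(J)\ge(r-1)\ell_0/4$, so $v(J)n^{3(r-1)/2}=O(2^{v(J)})$. Hence those containing a given pin have total weight $O(\sqrt n\,\Psi(y,2/n))=O(1)$. The sum over $I$ of the product of the weights is at most the exponential of the total weight, and (a) follows from~\eqref{psi}.

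(b) Identify $H_\pi$ with $\sH$ and regard $\pi'$ as a list $z_1,\ldots,z_n$ of the positions. Now let $I$ be the graph on $\{1,\ldots,n\}$ joining $i,i'$ when $|i-i'|\le2$ and $z_iz_{i'}\in\sH$; thus $\ov(\pi,\pi')\le|I|+3$. If $I$ has $f$ components $J$, counting isolated vertices, then the number of $\pi'$ giving $I$ is at most
\begin{equation}\label{tile}
n^2f!\prod\emb^*(J).
\end{equation}
Indeed, choose the embeddings of the components up to rotation, and the indices sent to positions $0$ and $1$. The components not yet placed must lie in $\{2,\ldots,n-1\}$, where each has a well-defined leftmost vertex. We place them one by one, choosing which of them covers the first free position.

Let $\kappa=10^{-4}$ and suppose first that $f>\kappa n$. With $u=n-f\ge|I|/2\ge(M-3)/2$ and $z=e^{1-\kappa/2}/n$, we have $f!\le n!\,e^{-\kappa u/2}z^u$. Since $u=\sum(v(J)-1)$, these $I$ contribute at most
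\[
n^2y^3\,n!\,e^{-\Omega(M)}\exp[n\Psi(y,z)]=n!\,e^{-\Omega(M)}.
\]

Now fix $f\le\kappa n$. Let $d_i$ be the number of earlier neighbours of $i$ in $I$, and again call $i$ exceptional if $d_i<2$. Split the exceptional indices into \emph{groups}, breaking wherever four successive indices are not exceptional. We claim that each group other than the first and last has at least two members, and that its final member $i$ has $d_i=1$. For $z_i,\ldots,z_{i+4}$ is a square path in $\sH$, say $0,1,2,3,4$. As $z_{i-1}$ is adjacent to $z_{i+1}$, it equals $-1$, so $d_i=1$. If $i$ were alone in its group, then $z_{i-5},\ldots,z_{i-1}$ would be a square path too, forcing $z_{i-2}=-2$ and $d_i=2$.

We have $f!\le2^{-f}(2f)^f$ and $y^{|I|}=y^{2n}\prod y^{d_i-2}$, and the product in~\eqref{tile} is at most $24$ to the number of exceptional indices. So we may charge $a=48f/y^2<1/50$ to each index that begins a component, and $b=O(1/y)$ to each other exceptional index (this includes the choice of its earlier neighbours). The first and last groups have total weight $O(n)$. By the claim, the other possible groups starting at a given index have total weight at most $\sum_{\ell\ge1}(4(a+b))^\ell b=O(b(a+b))$. As $nb(a+b)=O(f/y+1)$, the contribution of all $f\le\kappa n$ is at most
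\[
O(n^3y^{2n+3})\sum_f2^{-f}e^{O(f/y+1)}\le n^5y^{2n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
We build an $r$-tuple of paths one path after another and one vertex at a time. Let $\Gamma$ be the union of $H_\pi$, $\{uv\}$ and the edges used so far; it has maximum degree $O(1)$. Each edge added to $\Gamma$ costs a factor $p$. Call a step from the pair $(a,b)$ to the vertex $z$ \emph{old} if $az,bz\in\Gamma$, \emph{fresh} if $z$ is at distance at least $3$ in $\Gamma$ from both $a$ and $b$, and \emph{special} otherwise. The choices for a step have total cost $O(1)$, at most $np^2$, and $O(p)$ respectively.

A fresh step creates just one triangle, $abz$, so the next step of the same path is not old. Call $uv$ and the edges added in special steps \emph{special}. Every triangle of $\Gamma$ without a special edge lies in $H_\pi$ or was created by a fresh step. Consider the incidence graph between the edges of $\Gamma$ and the triangles of these two kinds. It has just one cycle, which has length $2n$ and comes from $H_\pi$, and only $O(K)$ of its nodes do not come from $H_\pi$. A run of old steps whose triangles have no special edge traces a path of length at most $2K$ in this graph. So from a given starting pair there are only $O(K)$ such runs.

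\emph{Mark} the special steps, and the old steps whose triangle has a special edge. An edge lies in at most two triangles of a square path, so if there are $x$ special steps then $O(x+1)$ steps are marked. Each maximal sequence of unmarked steps in a path consists of a run as above followed by fresh steps. Choosing the times of the marked steps and then the steps themselves, we get
\[
\E\,T_k(u,v)^r\le(np^2)^{kr}\sum_{x\ge0}K^{O(x+1)}p^x\le K^{O(1)}e^{kr}.\qedhere
\]
\end{proof}

We turn to probabilistic tools. Let $\pr$ be a product measure on the subsets of a finite set, with indicators $x_k$. For a function $U$ write $\partial_kU(B)=U(B\cup\{k\})-U(B\sm\{k\})$. We use the inequalities of Harris, Doob and Paley--Zygmund, and the Efron--Stein inequality (see~\cite{BLM}) in the form
\[
\Var U\le\E\sum_kx_k(\partial_kU)^2.
\]
We also need the dual form of Doob's inequality~\cite{BDG}: for $r\ge1$, nonnegative variables $Z_k$ and any filtration $(\cG_k)$,
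\begin{equation}\label{dual}
\Big\|\sum_k\E[Z_k\mid\cG_k]\Big\|_r\le r\Big\|\sum_kZ_k\Big\|_r.
\end{equation}
The following is a special case of Talagrand's convex distance inequality~\cite{Tal}.

\begin{lemma}\label{tal}
Let $t,\nu>0$. Suppose that for each $B\in\cB$ there is a vector $\alpha\ge0$ with $\sum\alpha_k^2\le\nu$ such that $\sum_{k\in B\sm A}\alpha_k\ge t$ for every $A\in\cA$. Then $\pr(\cA)\pr(\cB)\le e^{-t^2/4\nu}$.\qed
\end{lemma}

Finally, we need weighted forms of Janson's inequality (see~\cite{JLR}) and of the deletion method of Janson and Ruci\'nski~\cite{JR}.

\begin{lemma}\label{poly}
Let $U=\sum_Ac_A\prod_{k\in A}x_k$ have nonnegative coefficients, degree at most $d$ and mean $\mu$, and let $t,\ell>0$.

\textup{(a)} $\pr(U\le\mu-t)\le e^{-t^2/2\Delta}$, where $\Delta=\E\sum_kx_k(\partial_kU)^2$.

\textup{(b)} With probability at least $1-\exp[-t^2/(2d\ell(2\mu+t))]$, the random set has no subset $B$ such that $U(B)\ge\mu+t$ and $\partial_kU(B)\le\ell$ for all $k\in B$.
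\end{lemma}

\begin{proof}
(a) Let $U_A$ be the sum of the terms of $U$ meeting $A$, and $\mathcal E_A$ the event that $A$ is present. By Harris' inequality, for $s\ge0$,
\[
-\frac{d}{ds}\log\E e^{-sU}\ge\sum_Ac_A\pr(\mathcal E_A)\,\E[e^{-sU_A}\mid\mathcal E_A]\ge\mu-s\Delta.
\]
Now integrate and apply Markov's inequality with $s=t/\Delta$.

(b) Let $r=\lceil t/(2d\ell)\rceil$. The weighted number of $r$-tuples of pairwise disjoint sets $A$ that are present has mean at most $\mu^r$. If $B$ exists, choosing the sets greedily inside $B$ shows that this number is at least $(\mu+t/2)^r$. Markov's inequality finishes the proof.
\end{proof}

\section{Proof of the main result}\label{s:proof}

Set
\[
\eta=n^{-1/2+\eps},\qquad \xi=n^{-1/2+2\eps},\qquad D=n^{7\eps},\qquad D_1=n^{0.2}.
\]
Let $\delta=\xi p$ and define $q$ by $p=q+(1-q)\delta$, so that $q=(1-\xi+o(\xi))p$. We generate $G_{n,p}$ as $G\cup G'$, where $G\sim G_{n,q}$ and $G'\sim G_{n,\delta}$ are independent. Let $\cZ$ be the set of orderings with $H_\pi\sub G\cup G'$. Our smoothed count is
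\[
W=\E\big[\,|\cZ|\,\big|\,G\big]=\sum_\pi w_\pi,\qquad\text{where }w_\pi=\delta^{|H_\pi\sm G|}.
\]
Let $X_k$ be the number of $k$-vertex square paths in $G$, divided by its mean $(n)_kq^{2k-3}$, and put
\[
Y=n(X_K-X_{K-1}),\qquad \tW=n!\,p^{2n}\exp[Y-\sigma^2/2].
\]
The first of our three lemmas says that $\tW$ predicts $W$.

\begin{lemma}\label{count}
$Y/\sigma$ is asymptotically standard normal, and whp $|\log(W/\tW)|\le D_1$.
\end{lemma}

The other two pass from $W$ to an actual copy of $\sH$. For a random ordering and a set $Z$ of positions (or of pins), let $\col(Z)$ be the probability that two independent samples agree on $Z$. Set $h_0=n^{0.205}$ and $h=n^{0.21}$. A set $\cJ$ of pins is \emph{admissible} if it is a union of at most $h_0$ runs of consecutive pins and $h\le|\cJ|\le2h$. Call a graph $\Gamma$ on $[n]$ \emph{rich} if there is a family $\cF$ of orderings such that
\begin{itemize}
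\item[(R1)] $|\cF|\ge\exp[n^{0.22}]$, and distinct members of $\cF$ are distant;
\item[(R2)] $|H_\pi\sm\Gamma|\le h_0$ for all $\pi\in\cF$;
\item[(R3)] for a uniform member of $\cF$, $\col(\cJ)\le n^{-(3/2-\eps)|\cJ|}$ for all admissible $\cJ$.
\end{itemize}

\begin{lemma}\label{rich}
Whp, if $\tW\ge\exp[n^{0.23}]$ then $G\cup G'$ is rich.
\end{lemma}

\begin{lemma}\label{repair}
Whp, if $G_{n,p}$ is rich then it contains a copy of $\sH$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{count}]
Identify $\M$ with $\{1,\ldots,m\}$, let $x_k$ indicate that $k\in G$, and let $\cG_k$ be generated by $x_1,\ldots,x_k$. Put $a_k=\partial_kY$ and $g_k=\E[a_k\mid\cG_{k-1}]$, so that
\[
Y=\sum_k(x_k-q)g_k.
\]
Write $a_k=a_k^+-a_k^-$ and $g_k=g_k^+-g_k^-$, where the two parts come from $nX_K$ and $nX_{K-1}$. Each part is a polynomial with nonnegative coefficients. Let $\Lambda$ be the maximum of $|G|/n^2$ and all the quantities
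\[
b_j\quad\text{and}\quad\sum_kx_k\,\partial_jb_k\qquad(j\in\M,\ b\in\{a^+,a^-,g^+,g^-\}).
\]
This is an increasing function of $G$. On the decreasing event $\cD=\{\Lambda\le\eta\}$ we have $|a_k|,|g_k|\le\eta$ for all $k$, and $|G|\le n^2\eta$. Define
\[
V=\sum_kx_kg_k^2,\qquad V'=\sum_kx_ka_k^2,\qquad A_\pi=\sum_{k\in H_\pi}x_kg_k,\qquad A'_\pi=\sum_{k\in H_\pi}x_ka_k,
\]
and
\[
\cV=\cD\cap\{|V-\sigma^2|\le D,\ |V'-\rho|\le D\},\qquad d_\pi=\max\{|A_\pi-\sigma^2|,|A'_\pi-\rho|\}.
\]

Let $\hat g_k=g_k\one\{|g_k|\le\eta\}$, and let $\QQ_\pi$ be the probability measure on graphs with
\[
\frac{d\QQ_\pi}{d\pr}=\frac{w_\pi}{p^{2n}}\prod_{k\notin H_\pi}\big(1-(x_k-q)\hat g_k\big).
\]
Under $\QQ_\pi$, given $\cG_{k-1}$, the pair $k$ is present with probability $q/p$ if $k\in H_\pi$, and with probability $q(1-(1-q)\hat g_k)\le p$ otherwise. So both $\pr$ and $\QQ_\pi$ are stochastically dominated by the law $\pr^+$ of $H_\pi\cup G_{n,p}$.

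\begin{claim}\label{typical}
\textup{(a)} For each fixed $r$, $\E^+\Lambda^r\le n^{-r/2+o(1)}$. In particular $\pr^+(\cD^c)\le n^{-12}$.

\textup{(b)} Both $\pr(\cD\sm\cV)$ and $\QQ_\pi(\cD\sm\cV)$ are at most $e^{-\sqrt n}$, and for $t\ge D$,
\[
\QQ_\pi(\cD\cap\{d_\pi>t\})\le\exp[-t^2n^{-3\eps}].
\]
\end{claim}

We postpone the proof of the claim and first complete that of the lemma.

On $\cD$ we have $Y=\sum(x_k-q)\hat g_k$, and the squares of these martingale differences sum to $V+O(D)$. They are bounded by $\eta=o(\sigma)$, and $\cV$ holds whp. So the martingale central limit theorem~\cite[Theorem 3.2]{HH} gives the asymptotic normality of $Y/\sigma$.

\step{First and second moments.}
Put $u_\pi=w_\pi/\tW$ and $L=W/\tW=\sum u_\pi$. For $\theta\in\{1,2\}$ and $E\sub\M$ with $|E|\le4n$, Taylor's formula shows that on $\cV$,
\begin{equation}\label{density}
\sum_{k\notin E}\log\big(1-\theta(x_k-q)g_k\big)=-\theta Y+\theta\sum_{k\in E}x_kg_k-\frac{\theta^2\sigma^2}2+O(D).
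\end{equation}
(Besides $V-\sigma^2$, the errors are $O(nq\eta+n\eta^2+(mq^2+q|G|)\eta^2+|G|\eta^3)=O(n^{4\eps})$.) Thus on $\cV$,
\begin{equation}\label{single}
n!\,u_\pi=\exp[\sigma^2-A_\pi+O(D)]\,\frac{d\QQ_\pi}{d\pr},
\end{equation}
and Claim~\ref{typical}(b) gives
\begin{equation}\label{first}
\E\Big[\one_\cV\sum_\pi u_\pi e^{10d_\pi}\Big]\le e^{O(D)}.
\end{equation}
In particular $L\le e^{D_1}$ whp. It remains to bound $L$ from below.

For $t\ge D$ let $u_{\pi,t}=u_\pi\one_{\cV\cap\{d_\pi\le t\}}$, and write $\ov^*(\pi,\pi')=|(H_\pi\cap H_{\pi'})\sm G|$. We claim that for $\zeta\in\{1,2/\delta\}$,
\begin{equation}\label{pair}
\E\big[u_{\pi,t}\,u_{\pi',t}\,\zeta^{\ov^*(\pi,\pi')}\big]\le\frac{e^{O(t)-\sigma^2}}{n!^2}\,y_\zeta^{\ov(\pi,\pi')},
\qquad y_\zeta=e^{2\eta}\,\frac{q+(1-q)\delta^2\zeta}{p^2}.
\end{equation}
To see this, let $E=H_\pi\cup H_{\pi'}$ and note that
\[
\frac{w_\pi w_{\pi'}\zeta^{\ov^*(\pi,\pi')}}{p^{4n}(e^{-2\eta}y_\zeta)^{\ov(\pi,\pi')}}\prod_{k\notin E}\big(1-2(x_k-q)\hat g_k\big)
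\]
has mean $1$, as we see by integrating out $x_m,\ldots,x_1$ in turn. On $\cV\cap\{d_\pi,d_{\pi'}\le t\}$ we have $\sum_{k\in E}x_kg_k\ge2\sigma^2-2t-\eta\ov(\pi,\pi')$. So by~\eqref{density} the product above is at least $\exp[-2Y+2\sigma^2-2\eta\ov(\pi,\pi')-O(t)]$ there, which gives~\eqref{pair}.

Now $y_\zeta=(1+O(\xi))y_0$, and $y_1\le(1-\xi/2)/p$, whence $y_1^{2n}/n!\le e^{-\Omega(M)}$. So~\eqref{pair}, Proposition~\ref{overlap} and~\eqref{taylor} give, for $0\le\lambda=o(1)$,
\begin{align}
\E\sum_{\pi,\pi'\text{ close}}u_{\pi,t}u_{\pi',t}&\le e^{O(t)-\Omega(M)},\label{close}\\
\E\sum_{\pi,\pi'\text{ distant}}u_{\pi,t}u_{\pi',t}\,e^{\lambda(\ov(\pi,\pi')-\rho)}&\le e^{O(t+\lambda^2\sqrt n)}.\label{distant}
\end{align}

Let $\cD'$ be the decreasing event that $\pr(\cD^c\mid\cG_k)\le n^{-11}$ for all $0\le k\le m$. Since $\pr(\cD^c\mid\cG_k)\le\pr^+(\cD^c\mid\cG_k)$, Doob's inequality gives $\QQ_\pi(\cD')\ge\pr^+(\cD')\ge1-1/n$. Hence the variable $\one_{\cD'}\sum_\pi u_{\pi,D}$ has mean at least $e^{-O(D)}$, by~\eqref{single} and Claim~\ref{typical}(b). Its second moment is at most $e^{O(D)}$, by~\eqref{close} and~\eqref{distant}. So by the Paley--Zygmund inequality there is a constant $C$ with
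\begin{equation}\label{weak}
\pr\big(\cD'\cap\{L\ge e^{-CD}\}\big)\ge e^{-CD}.
\end{equation}

\step{The gradient of $\log L$.}
Take $t=D_1$ and $\lambda=n^{-0.15}$, so that $\lambda^2\sqrt n=D_1$. By Markov's inequality there is an event $\cB\sub\cD$ with $\pr(\cB)\le e^{-D_1}$ such that on $\cD\sm\cB$ the following hold: $\cV$ occurs, the sum in~\eqref{close} is at most $e^{-8D_1}$, the sum in~\eqref{distant} is at most $e^{O(D_1)}$, and (by~\eqref{first})
\begin{equation}\label{atypical}
\sum\{u_\pi:d_\pi>D_1\}\le e^{-8D_1}.
\end{equation}
Let $F=\max\{-D_1,\min\{\log L,0\}\}$. We claim that
\begin{equation}\label{gradient}
\sum_{k\in G}(\partial_kF)^2\le n^{0.36}\qquad\text{on }\cD\sm\cB.
\end{equation}
Deleting an edge increases $\log L$ by at most $\eta$, so the sum vanishes if $\log L<-D_1-1$. Suppose instead that $\log L\ge-D_1-1$, and sample $\pi,\pi'$ independently with probabilities $u_\pi/L$. Except with probability $e^{-D_1}$, we then have $d_\pi\le D_1$ and $\ov(\pi,\pi')\le\rho+O(D_1/\lambda)$. Let $\nu_k$ be the probability that $k\in H_\pi$, and write $\langle\cdot\rangle$ for the average over $\pi,\pi'$. Then
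\[
\sum_{k\in G}(\nu_k-a_k)^2\le\langle\ov(\pi,\pi')\rangle-2\langle A'_\pi\rangle+V'=O(n^{0.35}),
\]
the three terms $\rho$ cancelling. For $k\in G$ we have $\partial_k\log W=-\log(1-(1-\delta)\nu_k)$, which is at most $\log n$ and equals $\nu_k+O(\delta+\nu_k^2\log n)$. Hence
\[
|\partial_k\log L|=|\partial_k\log W-a_k|=O(\log n)\big(|\nu_k-a_k|+\eta^2+\delta\big),
\]
and~\eqref{gradient} follows.

\step{Concentration.}
Consider the martingale $F_k=\E[F\mid\cG_k]$, and call time $k$ \emph{safe} if $\pr(\cD^c\cup\cB\mid\cG_k)\le n^{-10}$. Always $|\partial_jF|\le D_1$, and on $\cD$ we have $|\partial_jF|\le\log n+\eta$ for all $j$. So at a safe time $k$ we have $|F_{k+1}-F_k|\le2\log n$ and, by~\eqref{gradient} and Efron--Stein, $\Var(F\mid\cG_k)\le2n^{0.36}$. By Doob's inequality, the conditional probability that the martingale later moves $3n^{0.18}$ away from $F_k$ is then less than $1/4$. Applying this at the successive times at which it has made such a move, we get, for integers $\ell\ge1$,
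\[
\pr\big(\text{all times are safe and }|F-\E F|\ge4\ell n^{0.18}\big)\le4^{-\ell}.
\]
Also, the probability that $\cD'$ occurs and some time is unsafe is at most $2n^{10}\pr(\cB)=o(e^{-CD})$. Taking $\ell=\lceil CD\rceil$ and comparing with~\eqref{weak}, we find an outcome with $F\ge-CD$ and $|F-\E F|\le4\ell n^{0.18}$. Thus $\E F\ge-O(n^{0.187})$. Since $F\le0$, Markov's inequality shows that $F>-D_1$ whp, as required.
\end{proof}

\begin{proof}[Proof of Claim~\ref{typical}]
(a) Norms here are taken under $\pr^+$. Let $T$ be the maximum of $T_k(u,v)e^{-k}$ over $u\ne v$ and $0\le k\le K$. Proposition~\ref{local}, with arbitrarily large exponent, gives $\|T\|_r\le n^{o(1)}$ for every fixed $r$. To specify a square path using the pair $j$, choose the place of $j$ in the path, then the vertex between its ends if there is one, and then the extensions in the two directions. As $(n)_Kq^{2K-3}=\Theta(n^{3/2}e^K)$, this shows that $a_j^\pm=O(Kn^{-1/2}T^3)$.

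The other quantities reduce to this one. For either sign, $g_j^\pm\le\E^+[a_j^\pm\mid\cG_{j-1}]$, and
\[
\sum_kx_k\partial_ja_k^\pm=\sum_kx_k\partial_ka_j^\pm\le2Ka_j^\pm,\qquad x_k\partial_jg_k^\pm\le\E^+[x_k\partial_ka_j^\pm\mid\cG_k].
\]
So by~\eqref{dual} each quantity in the definition of $\Lambda$ has $r$-norm at most $n^{-1/2+o(1)}$, for every fixed $r$. (This is clear for $|G|/n^2$.) There are $O(n^2)$ of them, and (a) follows.

(b) We first compute means. Let $\E^\pi$ refer to $H_\pi\cup G_{n,q}$, and let $y=(1-q)/q$. Write $P$ for the square of the path $1,\ldots,K$. For $J\sub P$ let $\chi_J$ be the average of $\prod_{k\in\psi(J)}(x_k/q-1)$ over injections $\psi:V(J)\to[n]$. Then $Y=n\sum\chi_J$, where $J$ runs over the subsets of $P$ that cover the vertex $K$. By orthogonality,
\[
\Var Y=n^2\sum_J\frac{\emb_K(J)\,y^{|J|}}{(n)_{v(J)}},\qquad \E^\pi Y=n\sum_J\frac{\emb(J)\,y^{|J|}}{(n)_{v(J)}},
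\]
where $\emb_K(J)\le\emb(J)/n$ counts the embeddings of $J$ in $P$ that use the vertex $K$. Equality holds here for connected $J$ of deficit $0$, and these contribute $\Sigma(y)+O(1)$ to each sum. By~\eqref{psi}, the other connected $J$ contribute $O(1)$, and those with $i\ge2$ components contribute at most $nK^{i-1}O(n^{-1/2})^i$. Hence both sums equal $\Sigma(y)+O(K)$. With an extra factor $|J|\le2K$ in each term, both equal $y\Sigma'(y)+O(K^2)$.

The two original sums are $(1-q)\E V$ and $(1-q)\E^\pi A_\pi$. The two modified ones are $(1-q)\E V'$ and $(1-q)\E^\pi A'_\pi$, since $\sum_k(x_k-q)a_k=n\sum|J|\chi_J$. As $y=(1+O(\xi))y_0$, we conclude that
\begin{equation}\label{means}
\E V,\ \E^\pi A_\pi=\sigma^2+o(D)\qquad\text{and}\qquad\E V',\ \E^\pi A'_\pi=\rho+o(D).
\end{equation}

Each of the four variables is a fixed linear combination of polynomials
\[
U_1=\sum_{k\in H_\pi}x_kb_k\qquad\text{or}\qquad U_2=\sum_kx_kb_kb'_k\qquad(b,b'\in\{a^\pm,g^\pm\}).
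\]
In multilinear form these have nonnegative coefficients and degree $O(K)$, and for $j\in G$,
\[
U_1\le2n\Lambda,\qquad\partial_jU_1\le2\Lambda,\qquad U_2\le n^2\Lambda^3,\qquad\partial_jU_2\le3\Lambda^2.
\]
A sample from $\QQ_\pi$ can be coupled to lie between samples from $\pr^-$ and $\pr^+$, where $\pr^-$ is the product measure with probabilities $q/p$ on $H_\pi$ and $(1-\eta)q$ elsewhere. By (a), $\E^+U_i\le n^{1/2+o(1)}$. The edge probabilities of $\pr^\pm$ are within a factor $1+O(\xi)$ of those of $H_\pi\cup G_{n,q}$, so
\[
\E^\pm U_i=(1+O(K\xi))\E^\pi U_i=\E^\pi U_i+o(D).
\]
Also $|\E^\pi U_2-\E U_2|\le6n\E^+\Lambda^2=o(D)$.

Apply Lemma~\ref{poly}(a) to $\pr^-$ and Lemma~\ref{poly}(b) to $\pr^+$ (or both to $\pr$). Since $\sum_jx_j\partial_jU_i=O(K)U_i$, we have $\Delta\le n^{o(1)}$ for $U_1$ and $\Delta\le n^{-1/2+o(1)}$ for $U_2$. On $\cD$ we may take $\ell=2\eta$ and $\ell=3\eta^2$ respectively, and $d_\pi=O(n\eta)$, so only $t=O(n\eta)$ matters. Thus the probability that $\cD$ occurs and $U_1$ deviates by $\Omega(t)$ is at most $\exp[-\Omega(t^2n^{-2\eps}/K)]$. The probability that $\cD$ occurs and $U_2$ deviates by $\Omega(D)$ is at most $\exp[-D^2n^{1/2-2\eps-o(1)}]$. With~\eqref{means}, this proves (b).
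\end{proof}

\begin{proof}[Proof of Lemma~\ref{rich}]
We keep the notation above. Let $\cT=\{\pi:d_\pi\le D_1\}$, which depends only on $G$, and let $N_\pi$ be the number of members of $\cZ$ close to $\pi$. For a set $\cJ$ of pins let
\[
\Pi(\cJ)=\sum2^{\ov^*(\pi,\pi')},
\]
summed over the distant pairs in $\cZ\cap\cT$ that agree on $\cJ$. Let $\Pi^*=\sum n^{(3/2-\eps/2)|\cJ|}\,\Pi(\cJ)$, summed over admissible $\cJ$. We first show that whp $G$ satisfies
\begin{equation}\label{three}
\E\Big[\sum_{\pi\in\cZ}N_\pi\,\Big|\,G\Big]\le n^6W,\qquad\E[\Pi(\emptyset)\mid G]\le e^{O(D_1)}W^2,\qquad\E[\Pi^*\mid G]\le e^{-h}W^2.
\end{equation}

The conditional mean $n_\pi=\E[N_\pi\mid G,\ \pi\in\cZ]$ is an increasing function of $G\sm H_\pi$ alone, and $\E n_\pi\le2n^5$ by Proposition~\ref{overlap}(b) with $y=1/p$. Given $G\cap H_\pi$, the ratio $w_\pi/W$ is decreasing. So Harris' inequality gives $\E\sum_\pi n_\pi w_\pi/W\le2n^5$, and the first bound holds whp.

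Next, $\pr(\pi,\pi'\in\cZ\mid G)=w_\pi w_{\pi'}\delta^{-\ov^*(\pi,\pi')}$. So~\eqref{pair} with $\zeta=2/\delta$ and Proposition~\ref{overlap}(a) give
\[
\E\big[\one_\cV\,\Pi(\cJ)/\tW^2\big]\le e^{O(D_1+|\cJ|)}n^{-3|\cJ|/2}.
\]
There are at most $n^{2h_0}$ admissible sets, and $D_1,h_0=o(h)$. The other two bounds now follow from Markov's inequality and Lemma~\ref{count}.

Fix a $G$ satisfying~\eqref{three}, \eqref{atypical}, $L\ge e^{-D_1}$ and $\tW\ge\exp[n^{0.23}]$. It suffices to show that $G\cup G'$ is then rich whp; from here on, probabilities refer to $G'$. Let $\cZ'=\{\pi\in\cZ\cap\cT:N_\pi\le n^7\}$. Then $\E|\cZ'|\ge W/2$ and $\E|\cZ'|^2\le e^{O(D_1)}W^2$. By the Paley--Zygmund and Markov inequalities, there is a set $\cB'$ of values of $G'$, of probability at least $e^{-O(D_1)}$, on which
\[
|\cZ'|\ge W/4,\qquad\Pi(\emptyset)\le e^{O(D_1)}W^2,\qquad\Pi^*\le e^{-h/2}W^2.
\]
For $B\in\cB'$, choose greedily a pairwise distant family $\cF_B\sub\cZ'$ of size at least $W/(4n^7)$. By the bound on $\Pi^*$, every subfamily containing at least half of $\cF_B$ satisfies (R1) and (R3). For $k\notin G$ let $\alpha_k$ be the fraction of $\pi\in\cF_B$ with $k\in H_\pi$, and for $k\in G$ let $\alpha_k=0$. Then $\sum\alpha_k^2$ is the mean of $\ov^*$ over pairs from $\cF_B$, which is $O(D_1)$ by the bound on $\Pi(\emptyset)$ and Jensen's inequality.

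Let $\cA$ be the set of $A$ for which $G\cup A$ is not rich. If $A\in\cA$ and $B\in\cB'$, then at least half of the $\pi\in\cF_B$ have more than $h_0$ edges outside $G\cup A$. These edges lie in $B$, so $\sum_{k\in B\sm A}\alpha_k\ge h_0/2$. Lemma~\ref{tal} now gives
\[
\pr(\cA)\le\exp[O(D_1)-\Omega(h_0^2/D_1)]=o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{repair}]
In this proof $G$ denotes $G_{n,p}$, and $s=n^{0.211}$. We cut holes around the missing edges and refill them with random vertices. This produces a widely spread set of edges whose addition creates a copy of $\sH$, something that a typical graph with no copy does not admit. We begin with two properties of $G$ that hold whp.

\step{Exchanging vertices.}
A \emph{frame} consists of disjoint sets $S,R$ of positions and injections $\chi,\phi:S\cup R\to[n]$, such that $|S\cup R|\le s$, all $\sH$-neighbours of $S$ lie in $S\cup R$, $\chi=\phi$ on $R$, and $\phi(S)$ is disjoint from $\chi(S\cup R)$. Let $E_S$ be the set of edges of $\sH$ meeting $S$, and $U=[n]\sm(\chi(S)\cup\phi(S))$. Put
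\[
\Gamma_\chi=\{(i,z)\in S\times U:\chi(i)z\in G\},\qquad\Gamma_\phi=\{(i,z)\in S\times U:\phi(i)z\in G\}.
\]
A \emph{candidate} is an ordering $\pi$ extending $\chi$ such that $H_\pi$ has no edge inside $\phi(S)$ and all its edges inside $U$ belong to $G$. Its \emph{demand} is $\{(i,z):\phi(i)z\in H_\pi\}\sub S\times U$. If $\Gamma_\chi$ contains the demand of some candidate $\pi$, then swapping $\chi(i)$ with $\phi(i)$ in $\pi$, for all $i\in S$, gives a copy of $\sH$ in $G\cup\phi(E_S)$. We claim that whp the following holds for every frame.
\begin{itemize}
\item[(P1)] If there is a probability distribution on the demands contained in $\Gamma_\phi$ whose marginals satisfy $\sum\alpha_{i,z}^2\le n^{-0.28}$, then $G\cup\phi(E_S)$ contains a copy of $\sH$.
\end{itemize}
Indeed, fix a frame and condition on $G[U]$, which determines the demands. The sets $\Gamma_\chi$ and $\Gamma_\phi$ are then independent samples from one product measure. If $\alpha$ is as in (P1) and $A$ contains no demand, then $\Gamma_\phi\sm A$ has $\alpha$-weight at least $1$. So by Lemma~\ref{tal}, (P1) fails for this frame with probability at most $\exp[-n^{0.28}/4]$. There are at most $n^{4s}$ frames, and the claim follows.

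\step{Counting boosters.}
If $G$ has no copy of $\sH$, call $T\sub\M\sm G$ a \emph{booster} if it is minimal such that $G\cup T$ has one. (Otherwise there are no boosters.) For a nonempty disjoint union $I$ of shapes, let $b(I)$ be the number of injections $\psi:V(I)\to[n]$ for which $\psi(I)$ is a booster. A booster $T$ lies in \emph{every} copy of $\sH$ in $G\cup T$. So a given graph arises as $G\cup\psi(I)$ from at most $\emb(I)$ pairs $(G,\psi)$ of this kind, and hence
\[
\E\,b(I)\le p^{-|I|}\emb(I).
\]
Let $v_i,j_i$ be the orders and deficits of the components of $I$. By Proposition~\ref{shapes}, the sum over all $I$ of $\prod_in^{-\eps(j_i+1)}1.2^{-v_i}$ is $o(1)$, and $\emb(I)\le\prod_in^{1+\eps(j_i+1)}$. So by Markov's inequality, whp
\begin{itemize}
\item[(P2)] $b(I)\le p^{-|I|}\prod_in^{1+2\eps(j_i+1)}1.2^{v_i}$ for all $I$.
\end{itemize}

Now suppose that $G$ satisfies (P1) and (P2), has maximum degree at most $4\sqrt n$, and is rich, but contains no copy of $\sH$. We will reach a contradiction.

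\step{Choosing the holes.}
Take $\cF$ as in (R1)--(R3), and call $\pi^{-1}(H_\pi\sm G)$ the set of \emph{flaws} of $\pi$. Replace $\cF$ by a subfamily, of relative size at least $n^{-2h_0}$, whose members all have the same (nonempty) set of flaws. For the uniform distribution on the new $\cF$ and admissible $\cJ$, we have $\col(\cJ)\le n^{4h_0-(3/2-\eps)|\cJ|}$.

Let $\gamma=3/2-2\eps$. For a set $\cJ$ of pins, let $\partial\cJ$ be the set of pins outside $\cJ$ that are next to a member of $\cJ$. Start with $\cJ$ consisting of a nearest pin to each flaw. As long as some nonempty $\cK\sub\partial\cJ$ has $\col(\cJ\cup\cK)>n^{-\gamma|\cK|}\col(\cJ)$, add such a $\cK$ to $\cJ$. Throughout, $\cJ$ consists of at most $h_0$ runs and $\col(\cJ)\ge n^{-2h_0-\gamma|\cJ|}$. So $\cJ$ never becomes admissible, and since it grows by at most $2h_0$ at a time, the process stops with $|\cJ|<h$.

Now choose $\pi\in\cF$ with probability proportional to the number of members of $\cF$ that agree with it on $\cJ$. Given $\pi$ on $\cJ$, this is uniform, and no ordering has probability more than $n^{2h}/|\cF|$. Write $\col'$ for the agreement probabilities of this distribution. By convexity,
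\begin{equation}\label{ends}
\col'(\cK)\le\col(\cJ\cup\cK)/\col(\cJ)\le n^{-\gamma|\cK|}\qquad\text{for all }\cK\sub\partial\cJ.
\end{equation}

Let $R$ be the set of positions in the pins of $\partial\cJ$, and $S$ the union of those arcs of $\ZZ_n\sm R$ that contain pins of $\cJ$. Then $|S\cup R|=O(\ell_0h)\le s$, and every flaw lies in $E_S$. Let $\chi$ be the restriction of $\pi$ to $S\cup R$. Let $\phi$ agree with $\chi$ on $R$ and be a uniformly random injection from $S$ to $[n]\sm\chi(S\cup R)$. This gives a random frame. From now on $G$ is fixed, and probabilities refer to $\pi$ and $\phi$.

We claim that
\begin{equation}\label{boost}
\pr\big(G\cup\phi(E_S)\text{ contains a copy of }\sH\big)=1-o(1).
\end{equation}
Let $\cF_\chi$ be the set of members of $\cF$ extending $\chi$. Then $\pr(|\cF_\chi|<n)\le n^{s+1+2h}/|\cF|=o(1)$. Fix $\chi$ with $|\cF_\chi|\ge n$, and let $\mu_k$ be the fraction of $\pi'\in\cF_\chi$ with $k\in H_{\pi'}$. By (R1), $\sum\mu_k^2\le M+2$. So the sum of $\mu_k^2$ over the pairs $k$ meeting $\phi(S)$ has mean $O(sM/n)=o(n^{-0.28})$. Also, the fraction of $\pi'\in\cF_\chi$ with an edge inside $\phi(S)$ has mean $O(s^2/n)=o(1)$. The remaining members of $\cF_\chi$ are candidates with demands in $\Gamma_\phi$, because all flaws lie in $E_S$. Whp the uniform distribution on them satisfies the hypothesis of (P1), and~\eqref{boost} follows.

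\step{The contradiction.}
By~\eqref{boost}, whp $\phi(I)$ is a booster for some nonempty $I\sub E_S$. Fix such an $I$. Suppose $V(I)$ meets $r_1$ pins of $\partial\cJ$ in one position and $r_2$ in both, and let $Z=V(I)\cap R$. These pins are not flaws, so $\pi$ maps them to edges of $G$. Hence $\pi$ on $Z$ determines $\pi$ on these pins up to $(4\sqrt n)^{r_1}$ choices. By~\eqref{ends} and Cauchy--Schwarz,
\[
\col'(Z)\le(4\sqrt n)^{r_1}n^{-\gamma(r_1+r_2)}\le n^{-|Z|+3\eps(r_1+r_2)}p^{-r_2}.
\]
Given $\pi$, any prescribed values of $\phi$ on $u$ positions of $S$ have probability at most $(n-2s)^{-u}$. As $s^2=o(n)$, a second use of Cauchy--Schwarz gives
\[
\pr(\phi(I)\text{ is a booster})^2\le2\,b(I)\,n^{-v(I)+3\eps(r_1+r_2)}p^{-r_2}.
\]

Let $I^+$ be $I$ together with the $r_2$ pins contained in $V(I)$; it determines $I$. After we insert (P2), the last bound becomes $2\prod\omega(J)$, over the components $J$ of $I^+$, with $\omega(J)$ as follows. Suppose $J$ has $v$ vertices and deficit $j$, meets $r$ pins of $\partial\cJ$, and contains $\ell\le r+1$ components of $I$, with deficits $j_1,\ldots,j_\ell$. Counting edges gives
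\begin{equation}\label{deficits}
0\le\sum j_i\le j+r-3(\ell-1).
\end{equation}
So $\sum(j_i+1)\le j+r+1$, and using $p\le n^{-1/2+\eps}$ we get
\[
\omega(J)=1.2^v\,p^{-(2v-3-j)}\,n^{-v+3\eps r+\ell+2\eps\sum(j_i+1)}\le0.45^v\,n^{\ell-(3+j)/2+\eps(3j+5r+5)}.
\]
If $r\le1$, then either $\ell=1$, or $\ell=2$ and $j\ge2$ by~\eqref{deficits}. If $r\ge2$, then $v\ge(r-1)\ell_0/4$, so $0.9^v\le n^{-3r}$. In each case
\[
\omega(J)\le2^{-v}n^{-0.48-\eps j}.
\]
Each shape has at most $s$ translates within $S\cup R$. So by Proposition~\ref{shapes},
\[
\sum_I\pr(\phi(I)\text{ is a booster})\le\sqrt2\,\Big(\exp\Big[s\sum_{\text{shapes}}2^{-v/2}n^{-0.24-\eps j/2}\Big]-1\Big)=O(sn^{-0.24})=o(1).
\]
This contradicts~\eqref{boost}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $p$ as in the theorem, Stirling's formula and $\sigma^2=4c\sqrt{n/e}$ give $\log(n!\,p^{2n})=\sigma^2/2+x\sigma+O(\log n)$. Thus
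\[
\log\tW=Y+x\sigma+O(\log n).
\]
By Lemmas~\ref{rich} and~\ref{repair}, whp $G\cup G'$ contains a copy of $\sH$ if $\log\tW\ge n^{0.23}$. On the other hand $\pr(\cZ\ne\emptyset\mid G)\le W$, so by Lemma~\ref{count}, whp it contains none if $\log\tW\le-n^{0.23}$. Since $n^{0.23}=o(\sigma)$ and $Y/\sigma$ is asymptotically standard normal, the probability of containing a copy tends to $1-\Phi(-x)=\Phi(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{hit}]
Let $T_n$ be the variable in the statement, and $a=\frac12\sqrt{c\sqrt e}$. For $p$ as in Theorem~\ref{main}, the probability that $G_{n,p}$ contains a copy of $\sH$ is $\pr(\tau\le B)$, where $B\sim\mathrm{Bin}(m,p)$ is independent of $\tau$. Normalised in the same way as $\tau$, the variable $B$ converges in distribution to $ax+N$, where $N$ is normal with mean $0$ and variance $\sqrt e/2$. So Theorem~\ref{main} shows that $(T_n)$ is tight, and that any subsequential limit $T$, taken independent of $N$, satisfies $\pr(T-N\le ax)=\Phi(x)$ for all $x$. Dividing characteristic functions, we find that $T$ is normal with mean $0$ and variance $a^2-\sqrt e/2=(c-2)\sqrt e/4$.
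\end{proof}

\begin{thebibliography}{99}

\bibitem{AKS} M. Ajtai, J. Koml\'os and E. Szemer\'edi, \emph{First occurrence of Hamilton cycles in random graphs}, Cycles in Graphs, North-Holland, 1985, 173--178.

\bibitem{ALWZ} R. Alweiss, S. Lovett, K. Wu and J. Zhang, \emph{Improved bounds for the sunflower lemma}, Ann. of Math. \textbf{194} (2021), 795--815.

\bibitem{Bol} B. Bollob\'as, \emph{The evolution of sparse graphs}, Graph Theory and Combinatorics, Academic Press, 1984, 35--57.

\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

\bibitem{BDG} D. L. Burkholder, B. J. Davis and R. F. Gundy, \emph{Integral inequalities for convex functions of operators on martingales}, Proc. Sixth Berkeley Symp. Math. Statist. Probab., vol.~II, 1972, 223--240.

\bibitem{Chin} B. Chin, \emph{Exact threshold and limiting distribution for non-linear Hamilton cycles}, arXiv:2411.13452.

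\bibitem{FSST} M. Fischer, N. \v{S}kori\'c, A. Steger and M. Truji\'c, \emph{Triangle resilience of the square of a Hamilton cycle in random graphs}, J. Combin. Theory Ser. B \textbf{152} (2022), 171--220.

\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, \emph{Thresholds versus fractional expectation-thresholds}, Ann. of Math. \textbf{194} (2021), 475--495.

\bibitem{Fri} A. M. Frieze, \emph{On the independence number of random graphs}, Discrete Math. \textbf{81} (1990), 171--175.

\bibitem{HH} P. Hall and C. C. Heyde, \emph{Martingale Limit Theory and Its Application}, Academic Press, 1980.

\bibitem{Jan} S. Janson, \emph{The numbers of spanning trees, Hamilton cycles and perfect matchings in a random graph}, Combin. Probab. Comput. \textbf{3} (1994), 97--126.

\bibitem{JLR} S. Janson, T. {\L}uczak and A. Ruci\'nski, \emph{Random Graphs}, Wiley, 2000.

\bibitem{JR} S. Janson and A. Ruci\'nski, \emph{The deletion method for upper tail estimates}, Combinatorica \textbf{24} (2004), 615--640.

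\bibitem{JKV} A. Johansson, J. Kahn and V. Vu, \emph{Factors in random graphs}, Random Structures Algorithms \textbf{33} (2008), 1--28.

\bibitem{KNP} J. Kahn, B. Narayanan and J. Park, \emph{The threshold for the square of a Hamilton cycle}, Proc. Amer. Math. Soc. \textbf{149} (2021), 3201--3208.

\bibitem{KS} J. Koml\'os and E. Szemer\'edi, \emph{Limit distribution for the existence of Hamiltonian cycles in a random graph}, Discrete Math. \textbf{43} (1983), 55--63.

\bibitem{KO} D. K\"uhn and D. Osthus, \emph{On P\'osa's conjecture for random graphs}, SIAM J. Discrete Math. \textbf{26} (2012), 1440--1457.

\bibitem{MPPS} T. Makai, M. Pasch, K. Petrova and L. Schiller, \emph{Sharp thresholds for higher powers of Hamilton cycles in random graphs}, arXiv:2502.14515.

\bibitem{NS} R. Nenadov and N. \v{S}kori\'c, \emph{Powers of Hamilton cycles in random graphs and tight Hamilton cycles in random hypergraphs}, Random Structures Algorithms \textbf{54} (2019), 187--208.

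\bibitem{PP} J. Park and H. T. Pham, \emph{A proof of the Kahn--Kalai conjecture}, J. Amer. Math. Soc. \textbf{37} (2024), 235--243.

\bibitem{Posa} L. P\'osa, \emph{Hamiltonian circuits in random graphs}, Discrete Math. \textbf{14} (1976), 359--364.

\bibitem{Rio} O. Riordan, \emph{Spanning subgraphs of random graphs}, Combin. Probab. Comput. \textbf{9} (2000), 125--148.

\bibitem{RW} R. W. Robinson and N. C. Wormald, \emph{Almost all regular graphs are Hamiltonian}, Random Structures Algorithms \textbf{5} (1994), 363--374.

\bibitem{Tal} M. Talagrand, \emph{Concentration of measure and isoperimetric inequalities in product spaces}, Publ. Math. IH\'ES \textbf{81} (1995), 73--205.

\bibitem{Zhu} M. Zhukovskii, \emph{Sharp thresholds for spanning regular subgraphs}, arXiv:2502.14794.

\end{thebibliography}

\end{document}
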